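\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\ba}{\mathbf a}
\newcommand{\lto}{\rightsquigarrow}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\Re}{\mathrm{Re}\,}
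\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}
\title{Strong local asymptotic normality for general quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local asymptotic normality is proved in the quantum Le Cam distance for independent copies of a normal state on an arbitrary von Neumann algebra. As in classical statistics, the only assumption is differentiability in quadratic mean at one point. There is no restriction on dimension, rank or spectrum. This strengthens the weak convergence theorem of Gu\c t\u a and Jen\v cov\'a and takes the strong theory to general mixed states of infinite dimensional systems.

For smooth finite dimensional families of constant rank, with any eigenvalue multiplicities, we construct explicit channels whose error is $O(r^2/\sqrt n)$ on local balls of radius $r$, and we show that the order $n^{-1/2}$ is optimal. We also prove that, for finite parameter sets, weak convergence of experiments implies strong convergence when the limit algebra is injective, and that this implication fails in general.
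\end{abstract}

\section{Introduction}

Much of large sample statistics rests on a single approximation. If $\theta\mapsto\sqrt{p_\theta}$ is differentiable in $L^2$ at $\theta_0$, then $n$ independent observations with density $p_{\theta_0+u/\sqrt n}$ carry asymptotically the same information about $u$ as one Gaussian vector whose mean is linear in $u$ \cite{LeCam}. The sample space is arbitrary and no other regularity is needed. The aim of this paper is to prove the quantum counterpart in the same generality.

Gu\c t\u a and Jen\v cov\'a \cite{GJ} identified the limit as a family of shifted Gaussian states on an algebra of canonical commutation relations. Their theorem concerns faithful states on a matrix algebra, with twice continuously differentiable eigenvalues and eigenvectors. It asserts \emph{weak} convergence, that is, convergence of the joint moments of Connes cocycles. They asked for a version under differentiability in quadratic mean, and for the relation with \emph{strong} convergence, in which channels turn each experiment into the other with vanishing error. The strong form is the one that transfers arbitrary quantum procedures in both directions; see \cite{FW} for a recent application to cloning. Another weak theory, based on quantum likelihood ratios, was developed in \cite{YFG,FY} and gives efficiency bounds for measurements.

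Strong convergence was proved for qubits in \cite{GK,GJK}, with error $O(n^{-1/4+\eta+\eta'})$ on balls of radius $n^\eta$, for any $\eta'>0$. Kahn and Gu\c t\u a \cite{KG} used Schur--Weyl duality to treat faithful states with simple spectrum in any finite dimension, and Lahiry and Nussbaum \cite{LN} extended this to low rank. Recently Yamaguchi and Tajima \cite{YT} allowed arbitrary rank and multiplicities for finite dimensional unitary orbits, on balls of radius $n^\eta$ with $\eta<1/4$. They deduced state conversion protocols with error $O(n^{-1/2+\eta'})$. Two-way approximations by classical-quantum Gaussian models, with error estimates, also serve as a tool in the appendices of \cite{KPT}. In infinite dimension, the independent case has been settled for pure states \cite{BGN}. To our knowledge, neither a strong theorem for general mixed states in infinite dimension nor the exact order of the error for mixed states in finite dimension was known.

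Our main result, Theorem \ref{th.main}, applies to normal states on any von Neumann algebra. For models with differentiable purifications it gives a necessary and sufficient condition for strong convergence to the Gaussian shift. The condition always holds under differentiability in quadratic mean (Corollary \ref{cor.dqm}). For density operators, it is therefore enough that $\theta\mapsto\sqrt{\rho_\theta}$ be differentiable at $\theta_0$ in Hilbert--Schmidt norm. For faithful states we obtain weak convergence as well, so the theorem of \cite{GJ} is a special case. The idea is to apply the central limit theorem both to the algebra and to its commutant, and then to build the channels from matrix approximations of the limit algebra.

Our second result is quantitative. For smooth finite dimensional models of constant rank, Theorem \ref{th.rate} bounds the Le Cam distance on the ball $|u|\le r$ by
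$$
Cr^2/\sqrt n .
$$
Eigenvalues and eigenvectors may both vary, and multiple eigenvalues may split. For $r=n^\eta$ the bound is $O(n^{-1/2+2\eta})$, which doubles the exponent of \cite{GJK}. Proposition \ref{prop.lower} gives a matching lower bound for fixed $r$.

Section \ref{sec.exp} contains a general criterion for strong convergence and relates it to weak convergence. Section \ref{sec.clt} gives the form of the central limit theorem that we need, and Section \ref{sec.lan} proves the main result. Section \ref{sec.rate} treats rates by a separate method, first for the rotation of the eigenspaces and then for the changes inside them. Section \ref{sec.qubit} specialises to qubits.

\section{Quantum statistical experiments}\label{sec.exp}

An experiment $\cE=(\cM,\omega_u:u\in I)$ is a family of normal states on a von Neumann algebra. We assume that $I$ has a base point $0$. A channel is a normal unital completely positive map. Inner products are linear in the second argument.

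\begin{definition}[\cite{GJ}]
For $\cE$ as above and $\cE'=(\cN,\omega'_u:u\in I)$ put
$$
\delta(\cE,\cE')=\inf_T\sup_u\|\omega_u\circ T-\omega'_u\|,\qquad
\Delta(\cE,\cE')=\max\{\delta(\cE,\cE'),\delta(\cE',\cE)\},
$$
where $T:\cN\to\cM$ ranges over channels. A sequence $\cE_n$ converges \emph{strongly} to $\cE$ if $\Delta(\cE_n,\cE)\to0$. When all states are faithful, it converges \emph{weakly} if the expectation in the base state of every word in the cocycles $[D\omega_{n,u},D\omega_{n,0}]_t$ and their adjoints tends to the corresponding expectation in $\cE$.
\end{definition}

An algebra $\cM\subset B(\cK)$ is \emph{injective} if it is the range of a norm one projection on $B(\cK)$. Equivalently, its identity map is a pointwise $\sigma$-weak limit of maps $\beta\circ\alpha$, where $\alpha:\cM\to M_k$ and $\beta:M_k\to\cM$ are channels and $M_k$ is a matrix algebra; see \cite{Connes} and \cite[Theorem 9.3.4, Proposition 3.8.2]{BO}. Such compositions form a convex set. By the Hahn--Banach theorem, for each norm compact set of normal states and each $\eta>0$ we can therefore arrange that
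\begin{equation}\label{eq.semi}
\|\omega\circ\beta\circ\alpha-\omega\|\le\eta\qquad\text{for all $\omega$ in that set.}
\end{equation}

\subsection{A criterion for strong convergence}

Let $V_n:\cK\to\cK_n$ be contractions between Hilbert spaces such that $V_n^*V_n\to1$ strongly. Write $\zeta_n\lto\zeta$ if $\|\zeta_n-V_n\zeta\|\to0$. Inner products converge along such sequences. A bounded sequence $x_n\in B(\cK_n)$ \emph{lifts} $x\in B(\cK)$ if
$$
x_nV_n\zeta\lto x\zeta,\qquad x_n^*V_n\zeta\lto x^*\zeta\qquad(\zeta\in\cK).
$$
Lifting respects sums, products, adjoints and the formation of matrices. By polynomial approximation it also respects continuous functions of selfadjoint operators.

\begin{definition}
For von Neumann algebras $\cM_n\subset B(\cK_n)$ and $\cM\subset B(\cK)$ we write $\cM_n\to\cM$ if the elements of $\cM$ having lifts in $\cM_n$ are strongly dense in $\cM$, and the elements of the commutant $\cM'$ having lifts in $\cM_n'$ are strongly dense in $\cM'$.
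\end{definition}

This adapts convergence in the Effros--Mar\'echal topology, as described by Haagerup and Winsl\o w \cite{HW}, to varying Hilbert spaces. Given unit vectors $\zeta_{n,u}\in\cK_n$ and $\zeta_u\in\cK$, let $\omega_{n,u}$ and $\omega_u$ be their vector states on $\cM_n$ and $\cM$, and let $\cE_n$ and $\cE$ be the resulting experiments.

\begin{theorem}\label{th.crit}
Suppose that $\cM_n\to\cM$ with $\cM$ injective, that $\{\zeta_u:u\in I\}$ is relatively compact, and that $\sup_u\|\zeta_{n,u}-V_n\zeta_u\|\to0$. Then $\Delta(\cE_n,\cE)\to0$.
\end{theorem}

\begin{proof}
Fix $\eta>0$ and choose $\alpha,\beta$ satisfying \eqref{eq.semi} on the closure of $\{\omega_u\}$.

We first bound $\delta(\cE_n,\cE)$. Factorising the positive matrix $[\beta(e_{ij})]\in M_k(\cM)$ gives $\beta(m)=v^*(m\otimes1)v$, where $v$ is a column of $k^2$ elements of $\cM$ and $v^*v=1$. By Kaplansky's density theorem there is a column $w$ with liftable entries such that $\|w\|\le1$ and $\sup_u\|(w-v)\zeta_u\|\le\eta$. Let $w_n$ be a lift of $w$ over $\cM_n$. Replacing it by $w_nf(w_n^*w_n)$, with $f(t)=\min(1,t^{-1/2})$, we may assume $\|w_n\|\le1$. With $\mathrm{tr}$ the normalised trace,
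$$
\beta_n(m)=w_n^*(m\otimes1)w_n+\mathrm{tr}(m)(1-w_n^*w_n)
$$
is a channel $M_k\to\cM_n$. Let $\tilde\beta$ be given by the same formula with $w$. Then $\|\omega_u\circ\tilde\beta-\omega_u\circ\beta\|\le4\eta$. Since $M_k$ is finite dimensional and $\{\zeta_u\}$ is relatively compact, $\omega_{n,u}\circ\beta_n\to\omega_u\circ\tilde\beta$ in norm, uniformly in $u$. The channels $\beta_n\circ\alpha$ thus give $\limsup_n\delta(\cE_n,\cE)\le5\eta$.

For the other direction, extend $\alpha$ to a channel $\tilde\alpha:B(\cK)\to M_k$. This is possible because $\alpha$ corresponds to a normal positive functional on $M_k(\cM)$, which extends to one on $M_k(B(\cK))$. Define channels $T_n:\cM_n\to\cM$ by
$$
T_n(x)=\beta\circ\tilde\alpha\big(V_n^*xV_n+\omega_{n,0}(x)(1-V_n^*V_n)\big).
$$
Take any $u_n\in I$ and any contractions $x_n\in\cM_n$. Every subsequence has a subnet along which $\zeta_{u_n}\to\zeta$ in norm and $V_n^*x_nV_n\to x$ $\sigma$-weakly. If $y\in\cM'$ has a lift $y_n\in\cM_n'$, then passing to the limit in
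$$
\<V_nf,x_ny_nV_ng\>=\<y_n^*V_nf,x_nV_ng\>\qquad(f,g\in\cK)
$$
gives $xy=yx$. Hence $x\in\cM$. Along the subnet,
$$
|\omega_{u_n}(T_n(x_n))-\omega_{n,u_n}(x_n)|\to|\<\zeta,(\beta\circ\alpha(x)-x)\zeta\>|\le\eta .
$$
It follows that $\limsup_n\delta(\cE,\cE_n)\le\eta$.
\end{proof}

\subsection{Relation with weak convergence}

We recall some modular theory \cite{Tak}. Let $\zeta_0,\zeta_u$ be cyclic and separating for $\cM$, and let $S$ be the closure of $x\zeta_0\mapsto x^*\zeta_u$, $x\in\cM$. Then $S^*$ is the closure of $y\zeta_0\mapsto y^*\zeta_u$, $y\in\cM'$. The operator $\bD_u=S^*S$ is nonsingular and $[D\omega_u,D\omega_0]_t=\bD_u^{it}\bD_0^{-it}$. If both vectors lie in a natural positive cone with conjugation $J$, then $S=J\bD_u^{1/2}$.

\begin{lemma}\label{lem.weak}
If $\cM_n\to\cM$, $\zeta_{n,u}\lto\zeta_u$ for each $u$, and all these vectors are cyclic and separating, then $\cE_n\to\cE$ weakly.
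\end{lemma}

\begin{proof}
Fix $u$ and put $R=(1+\bD_u)^{-1}$. Let $S_n,R_n$ be the corresponding operators for $\cM_n$. Given $\zeta\in\cK$, let $f=R\zeta$ and $g=Sf$, so that $f+S^*g=\zeta$. By Kaplansky's theorem, liftable elements applied to $\zeta_0$ give cores for $S$ and $S^*$. A diagonal argument yields $f_n\in D(S_n)$ and $g_n\in D(S_n^*)$ with
$$
f_n\lto f,\qquad S_nf_n\lto g,\qquad g_n\lto g,\qquad S_n^*g_n\lto S^*g .
$$
Since $\|S_nR_n\|\le1/2$,
$$
R_n(f_n+S_n^*g_n)-f_n=(S_nR_n)^*(g_n-S_nf_n)\to0 .
$$
So $R_n$ lifts $R$. Now $\bD_u^{it}$ is a bounded function of $R$ which is continuous on $(0,1)$, and the vectors $\chi(R)\zeta$ with $\chi\in C_c(0,1)$ are dense. Testing on these vectors shows that $\bD_{n,u}^{it}$ lifts $\bD_u^{it}$. Hence every word in the cocycles of $\cE_n$ lifts the same word for $\cE$.
\end{proof}

In \cite{GJ}, weak convergence is shown to imply strong convergence for finite parameter sets when the experiments are uniformly dominated and of type I with discrete centre. Results of the same kind for pure states and certain mixtures are in \cite{GKG}. Theorem \ref{th.crit} shows that a condition on the limit alone is enough.

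\begin{corollary}\label{cor.ws}
Let $I$ be finite and let $\cE_n\to\cE$ weakly. If the cocycles of $\cE$ generate an injective algebra, then $\Delta(\cE_n,\cE)\to0$.
\end{corollary}

\begin{proof}
Each experiment is equivalent to its restriction to the algebra generated by its cocycles \cite{JP}. Put these algebras in standard form, with $\zeta_{n,u},\zeta_u$ in the natural cones. Let $G$ be the countable group of formal words in cocycles with rational times, and let $\pi_n,\pi$ be its representations. The vectors $\pi(g)\zeta_0$ are total, and their Gram matrix is the entrywise limit of that of the $\pi_n(g)\zeta_{n,0}$.

Apply Gram--Schmidt to get an orthonormal basis $\pi(x_j)\zeta_0$ with $x_j\in\mathbb C[G]$. Let $V_n$ send the first $k_n$ basis vectors to the orthonormalisation of the $\pi_n(x_j)\zeta_{n,0}$, and the others to zero. If $k_n$ increases slowly enough to $\dim\cK$, then $V_n^*V_n\to1$ and $\pi_n(g)\zeta_{n,0}\lto\pi(g)\zeta_0$. Hence $\pi_n(g)$ lifts $\pi(g)$.

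For $g,h\in G$ consider
$$
F_n(t)=\<\pi_n(h)\zeta_{n,0},\bD_{n,u}^{it}\pi_n(g)\zeta_{n,0}\>
$$
and the analogous function $F$. These are continuous and bounded by one on $-1\le\Im t\le0$, and analytic inside. For real $t$ the cocycle identity expresses them as expectations of words, so $F_n(t)\to F(t)$. Subharmonicity of $\log|F_n-F|$ and Fatou's lemma give convergence at $t=-i/2$. The vectors $\bD_{n,u}^{1/2}\pi_n(g)\zeta_{n,0}=J_n\pi_n(g)^*\zeta_{n,u}$ and their counterpart in $\cK$ have norm one, so
$$
J_n\pi_n(g)^*\zeta_{n,u}\lto J\pi(g)^*\zeta_u .
$$
The empty word gives $\zeta_{n,u}\lto\zeta_u$. The choice $u=0$ gives $J_nV_n-V_nJ\to0$ strongly, so $J_n\pi_n(g)J_n$ lifts $J\pi(g)J$. Thus $\cM_n\to\cM$, and Theorem \ref{th.crit} applies.
\end{proof}

\begin{example}
Injectivity cannot be omitted. Let $\cM$ be the von Neumann algebra of the free group on generators $g_1,g_2$, with trace $\tau$. Take $\tau$ as base state, together with the four states with densities $h=1+\frac12\Re g_j$ and $h=1+\frac12\Im g_j$. Define $\cE_n$ in the same way on finite quotients whose kernels decrease to the trivial group and do not contain $g_1,g_2$. The cocycles are $h^{it}$, so polynomial approximation gives $\cE_n\to\cE$ weakly.

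Suppose the convergence were strong. Composing the channels in the two directions gives maps $\cM\to\cM$ which factor through finite dimensional algebras. A pointwise $\sigma$-weak cluster point $\Gamma$ preserves all five states. It is then a contraction of $L^2(\tau)$ with $\tau(h\Gamma(h))=\tau(h^2)$, so it fixes each $h$ and hence $g_1,g_2$. These unitaries therefore lie in its multiplicative domain, and $\Gamma=\mathrm{id}$. This would make $\cM$ injective, which is false because the free group is not amenable.
\end{example}

\section{Central limit theorem for an algebra and its commutant}\label{sec.clt}

Let $\cA\subset B(\cH)$ be a von Neumann algebra and let $\xi$ be a unit vector, with vector state $\varphi$. Let $s\in\cA$ and $s'\in\cA'$ be the projections onto $\overline{\cA'\xi}$ and $\overline{\cA\xi}$. Thus $s$ is the support of $\varphi$. Put
$$
\cH_1=\overline{\cA\xi+\cA'\xi}\ominus\mathbb C\xi,\qquad
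K=\overline{\{b\xi:b\in\cA^{sa},\ \<\xi,b\xi\>=0\}},
$$
and define $K'$ like $K$ with $\cA'$ in place of $\cA$. Both are real subspaces of $\cH_1$. A vector $h\perp\xi$ belongs to $\cH_1$ exactly when $(1-s)(1-s')h=0$.

The symmetric Fock space $\cF(\cH_1)\subset\cF(\xi^\perp)$ is spanned by exponential vectors, with $\<e(h),e(h')\>=e^{\<h,h'\>}$. The coherent vectors are $c(h)=e^{-\|h\|^2/2}e(h)$, and the Weyl operators act by
$$
W(k)e(h)=\exp\big(-\tfrac12\|k\|^2+i\<k,h\>\big)\,e(h+ik).
$$
The limit algebra is $\cR=\{W(k):k\in K\}''\subset B(\cF(\cH_1))$.

For a real subspace $L$ let $L^\sigma=\{f:\Im\<f,k\>=0\text{ for all }k\in L\}$. We use two known results. Araki's duality theorem \cite{Araki,EO} states that $\{W(k):k\in L\}'=\{W(k):k\in L^\sigma\}''$ for every closed real subspace $L$. Secondly, if $\xi$ is cyclic and separating for $\mathcal B$, then $(\mathcal B^{sa}\xi)^\sigma$ is the closure of $(\mathcal B')^{sa}\xi$ \cite{RvD}.

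\begin{lemma}\label{lem.dual}
We have $\cR'=\{W(k):k\in K'\}''$, and $\cR$ is injective.
\end{lemma}

\begin{proof}
The space $\mathbb C\xi\oplus\cH_1$ is the orthogonal sum of $ss'\cH$, $(1-s)s'\cH$ and $s(1-s')\cH$. For $x\in\cA$, the selfadjoint element $(1-s)xs+sx^*(1-s)$ sends $\xi$ to $(1-s)x\xi$. Using this and its analogue for $\cA'$, we get
\begin{align*}
\overline{\cA^{sa}\xi}&=\overline{(s\cA s)^{sa}\xi}\ \oplus\ (1-s)s'\cH\ \oplus\ 0,\\
\overline{(\cA')^{sa}\xi}&=\overline{(s'\cA's')^{sa}\xi}\ \oplus\ 0\ \oplus\ s(1-s')\cH .
\end{align*}
On $ss'\cH$ the two reduced algebras are each other's commutants, and $\xi$ is cyclic for both. The displayed spaces are therefore symplectic complements. They equal $\mathbb R\xi\oplus K$ and $\mathbb R\xi\oplus K'$, so $K^\sigma=K'$ in $\cH_1$. Araki's theorem gives the first claim.

Consequently $\cR$ is the fixed point algebra of the abelian group $\{\mathrm{Ad}\,W(k):k\in K'\}$. Averaging with an invariant mean gives a norm one projection onto $\cR$.
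\end{proof}

To compare $\cF(\xi^\perp)$ with $\cH^{\otimes n}$ we use the familiar discrete approximation of Fock space \cite{Meyer}:
$$
V_ne(h)=(\xi+h/\sqrt n)^{\otimes n}.
$$
Expanding $(1+\<h,h'\>/n)^n$ shows that this defines a contraction, and that $V_n^*V_n$ equals $\prod_{j=0}^{k-1}(1-j/n)$ on the $k$-particle space. In particular $V_n^*V_n\to1$ strongly.

\begin{theorem}\label{th.clt}
With respect to the restrictions of $V_n$ to $\cF(\cH_1)$, we have $\cA^{\otimes n}\to\cR$.
\end{theorem}

\begin{proof}
Let $b$ be a selfadjoint element of $\cA$ or $\cA'$ with $\<\xi,b\xi\>=0$, and let $h\in\cH_1$. Expanding the exponential gives
$$
e^{ib/\sqrt n}(\xi+h/\sqrt n)=\lambda_n(\xi+h_n/\sqrt n),
$$
where $h_n\perp\xi$, $h_n\to h+ib\xi$ and
$$
\lambda_n=1+n^{-1}\big(i\<b\xi,h\>-\tfrac12\|b\xi\|^2\big)+O(n^{-3/2}).
$$
Hence $(e^{ib/\sqrt n})^{\otimes n}V_ne(h)=\lambda_n^nV_ne(h_n)\lto W(b\xi)e(h)$. The same holds for $-b$, so $(e^{ib/\sqrt n})^{\otimes n}$ lifts $W(b\xi)$. This lift belongs to $\cA^{\otimes n}$ if $b\in\cA$, and to its commutant if $b\in\cA'$. Lemma \ref{lem.dual} and the strong continuity of $W$ finish the proof.
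\end{proof}

\section{Local asymptotic normality for normal states}\label{sec.lan}

We keep the notation of Section \ref{sec.clt}. Let $\varphi_{n,u}$, $u\in I$, be states on $\cA$ given by unit vectors $\xi_{n,u}$, with $\xi_{n,0}=\xi$ and with phases chosen so that $\<\xi,\xi_{n,u}\>\ge0$. We assume that
\begin{equation}\label{eq.diff}
\sup_{u\in I}\|\sqrt n(\xi_{n,u}-\xi)-h_u\|\to0,\qquad\{h_u:u\in I\}\text{ is relatively compact}.
\end{equation}
The set $I$ need not be finite dimensional. Since $\<\xi,\xi_{n,u}\>=1-\frac12\|\xi_{n,u}-\xi\|^2$, we have $h_u\perp\xi$.

Let $P$ be the projection onto $\cH_1$ and let $\phi_u$ be the vector state of $c(Ph_u)$ on $\cR$. For centred $b\in\cA^{sa}$,
\begin{equation}\label{eq.limit}
\phi_u(W(b\xi))=\exp\big(-\tfrac12\varphi(b^2)+i\dot\varphi_u(b)\big),\qquad
\dot\varphi_u(b)=2\Re\<b\xi,h_u\>=\lim_n\sqrt n\,\varphi_{n,u}(b).
\end{equation}
For a faithful state on a matrix algebra this is the Gaussian shift of \cite{GJ}, without the field of the identity, which carries no information. Set
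$$
\cE_n=(\cA^{\otimes n},\varphi_{n,u}^{\otimes n}:u\in I),\qquad\cG=(\cR,\phi_u:u\in I).
$$

\begin{theorem}\label{th.main}
Assume \eqref{eq.diff}. Then $\Delta(\cE_n,\cG)\to0$ if and only if
\begin{equation}\label{eq.tangent}
(1-s)(1-s')h_u=0\qquad\text{for all }u\in I.
\end{equation}
If the vectors $\xi_{n,u}$ are cyclic and separating, then $\cE_n\to\cG$ both strongly and weakly.
\end{theorem}

\begin{proof}
For large $n$ write $\xi_{n,u}=\lambda_{n,u}(\xi+h_{n,u}/\sqrt n)$ with $h_{n,u}\perp\xi$. Uniformly in $u$, we have $h_{n,u}\to h_u$ and $\lambda_{n,u}^n\to e^{-\|h_u\|^2/2}$. Since $\xi_{n,u}^{\otimes n}=\lambda_{n,u}^nV_ne(h_{n,u})$, it follows that
$$
\sup_u\|\xi_{n,u}^{\otimes n}-V_nc(h_u)\|\to0 .
$$
Under \eqref{eq.tangent} the vectors $c(h_u)$ form a relatively compact subset of $\cF(\cH_1)$. Strong convergence follows from Theorem \ref{th.crit}, Lemma \ref{lem.dual} and Theorem \ref{th.clt}.

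Conversely, let $T_n:\cA^{\otimes n}\to\cR$ be channels with $\|\phi_u\circ T_n-\varphi_{n,u}^{\otimes n}\|\to0$ for all $u$. Let $y$ be a $\sigma$-weak cluster point of $T_n(s^{\otimes n})$. Then $0\le y\le1$ and
$$
\phi_u(y)=\lim_n\big(1-\|(1-s)\xi_{n,u}\|^2\big)^n=e^{-\|(1-s)h_u\|^2}.
$$
In particular $\phi_0(y)=1$, so $y$ dominates the support of $\phi_0$. By Lemma \ref{lem.dual} that support is the projection onto $\overline{\cR'c(0)}=\cF(s\cH\ominus\mathbb C\xi)$. Its expectation in $\phi_u$ is $e^{-\|(1-s)s'h_u\|^2}$. Hence $\|(1-s)h_u\|\le\|(1-s)s'h_u\|$, which is \eqref{eq.tangent}.

In the cyclic and separating case $s=s'=1$, so \eqref{eq.tangent} holds and the vacuum is cyclic for $\cR$ and $\cR'$. The same is true of $c(h_u)=W(-ih_u)c(0)$, because Weyl operators normalise $\cR$. Lemma \ref{lem.weak} gives weak convergence.
\end{proof}

Condition \eqref{eq.tangent} excludes rare events outside the support of $\varphi$. For instance, the distributions $(1-\theta^2,\theta^2)$ have the smooth purifications $(\sqrt{1-\theta^2},\theta)$, but their local limit at $0$ is Poisson. As in the classical theory, this cannot happen when the \emph{positive} square root is differentiable.

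\begin{definition}
A family of normal states $\varphi_\theta$, indexed by an open subset of $\mathbb R^m$, is \emph{differentiable in quadratic mean} at $\theta_0$ if its representatives $\xi_\theta$ in the natural cone of the standard form of $\cA$ are norm differentiable at $\theta_0$. For density operators this means that $\theta\mapsto\sqrt{\rho_\theta}$ is differentiable at $\theta_0$ in Hilbert--Schmidt norm.
\end{definition}

\begin{corollary}\label{cor.dqm}
Let $\varphi_\theta$ be normal states on any von Neumann algebra $\cA$, differentiable in quadratic mean at $\theta_0$. For every bounded $I\subset\mathbb R^m$ containing $0$,
$$
\Delta\Big(\big(\cA^{\otimes n},\varphi_{\theta_0+u/\sqrt n}^{\otimes n}:u\in I\big),\ \cG\Big)\to0 .
$$
If the states are faithful, weak convergence holds too.
\end{corollary}

\begin{proof}
Vectors of the cone have nonnegative inner products, and \eqref{eq.diff} holds with $h_u$ linear in $u$. The projection $(1-s)(1-s')=(1-s)J(1-s)J$ preserves the cone and annihilates $\xi=\xi_{\theta_0}$. It therefore maps both $h_u$ and $h_{-u}=-h_u$ into the cone. Since the cone contains no line, \eqref{eq.tangent} holds. Cone vectors of faithful states are cyclic and separating, which gives the last claim.
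\end{proof}

For example, the corollary covers $e^{-i\theta H}\rho e^{i\theta H}$ for every density operator $\rho$ and every selfadjoint $H$, possibly unbounded, with finite second moment in $\rho$.

\section{Rate of convergence in finite dimension}\label{sec.rate}

Let $\rho_\theta$ be $d\times d$ density matrices whose rank is constant on a neighbourhood of $\theta_0\in\mathbb R^m$. Assume that
\begin{equation}\label{eq.smooth}
\rho_{\theta_0+v}=\rho+\dot\rho(v)+O(|v|^2)
\end{equation}
with $\dot\rho$ linear, and put $\varphi=\Tr(\rho\,\cdot)$. We write $\cE_n^r$ and $\cG^r$ for the local experiment and the Gaussian shift \eqref{eq.limit} on $|u|\le r$. Throughout this section,
$$
r\ge1,\qquad\ep=n^{-1/2},\qquad\kappa=\ep r^2,
$$
and $\kappa$ is smaller than a suitable constant. Constants depend on the model but not on $n,r,u$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.

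\subsection{The limit experiment and a simpler family}

Write $\rho=\sum_i\lambda_i|e_i\>\<e_i|$, with support $s$. Let
$$
\cN=\{x\in sM_ds:[x,\rho]=0\},\qquad\cX=\{a\in\cN^{sa}:\varphi(a)=0\}.
$$
The state $\varphi$ is a faithful trace on $\cN$, and $\cX$ is a Euclidean space with $(a,a')=\varphi(aa')$ and norm $|a|$. The algebra $\cN$ is noncommutative when a positive eigenvalue is repeated. Let $\gamma_l$ be the normal density on $\cX$ with mean $l$ and identity covariance.

To each pair $\alpha=(i,j)$ with $\lambda_i>\lambda_j$ we associate the matrix $b_\alpha=|e_i\>\<e_j|/\sqrt{\lambda_i-\lambda_j}$, the number $q_\alpha=\lambda_j/\lambda_i$, and an oscillator with annihilation operator $\ba_\alpha$. Let $\Phi_0=\bigotimes_\alpha(1-q_\alpha)q_\alpha^{\ba_\alpha^*\ba_\alpha}$, where $q_\alpha=0$ gives the vacuum. For a complex vector $z$ put
$$
G(z)=\sum_\alpha(z_\alpha b_\alpha^*-\bar z_\alpha b_\alpha),\quad
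D(z)=\exp\sum_\alpha(z_\alpha\ba_\alpha^*-\bar z_\alpha\ba_\alpha),\quad
\Phi_z=D(z)\Phi_0D(z)^* .
$$
The first and second moments of $b_\alpha,b_\alpha^*$ in $\varphi$ equal those of $\ba_\alpha,\ba_\alpha^*$ in $\Phi_0$. In particular $\varphi([b_\alpha,G(z)])=z_\alpha$. Positivity forces $(1-s)\dot\rho(u)(1-s)=0$, so
$$
\dot\rho(u)=\rho\,l+[G(z),\rho],
$$
with $l=l(u)\in\cX$ and $z_\alpha=\Tr(\dot\rho(u)b_\alpha)$ linear in $u$. In the estimates we may assume $|l|,|z|\le r$, after multiplying $r$ by a constant.

Apart from its block on the kernel of $\rho$, a centred selfadjoint matrix has the form $b=a+\sum(w_\alpha b_\alpha^*+\bar w_\alpha b_\alpha)$ with $a\in\cX$. The assignment
$$
W(b\xi)\mapsto e^{i(a,\cdot)}\otimes\exp\Big(i\sum(w_\alpha\ba_\alpha^*+\bar w_\alpha\ba_\alpha)\Big)
$$
preserves the Weyl relations and turns \eqref{eq.limit} into the characteristic function of $\gamma_l\otimes\Phi_z$. Both base states have central support one, so uniqueness of the GNS representation extends it to an isomorphism of von Neumann algebras. Thus
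$$
\cG^r\cong(\gamma_{l(u)}\otimes\Phi_{z(u)}:|u|\le r).
$$

Following \cite{GJ}, we first pass to a family in which the two kinds of parameters are separated. Put
$$
\tau_a=\rho e^a/\varphi(e^a)\quad(a\in\cX),\qquad\tilde\rho=e^{\ep G(z)}\tau_{\ep l}\,e^{-\ep G(z)}.
$$

\begin{lemma}\label{lem.simple}
$\|\rho_{\theta_0+\ep u}^{\otimes n}-\tilde\rho^{\otimes n}\|_1\le C\kappa$.
\end{lemma}

\begin{proof}
The two matrices differ by $O(\ep^2r^2)$. They have the rank of $\rho$ and are close to it, so their spectra lie in $\{0\}\cup[c,1]$. The square root is Lipschitz on this set, and hence their square roots differ by $O(\ep^2r^2)$ in Hilbert--Schmidt norm. For any two states, comparison of purifications gives
$$
\|\sigma^{\otimes n}-\sigma'^{\otimes n}\|_1\le2\big(1-(\Tr\sqrt\sigma\sqrt{\sigma'})^{2n}\big)^{1/2}\le2\sqrt n\,\|\sqrt\sigma-\sqrt{\sigma'}\|_2 ,
$$
and the claim follows.
\end{proof}

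\subsection{Rotation of the eigenspaces}

We move the parameter $z$ into the oscillators by one unitary. An atom-field coupling was used for this purpose in \cite{GJK}. Here we take a beam splitter interaction with one mode for each $\alpha$:
$$
\Lambda=\sum_\alpha(b_\alpha\otimes\ba_\alpha^*-b_\alpha^*\otimes\ba_\alpha),\qquad
\Lambda_n=\ep\sum_{k=1}^n\Lambda^{(k)},\qquad U_t=e^{t\Lambda_n}.
$$
The term $\Lambda^{(k)}$ couples the $k$-th system to the common oscillators. Finite particle vectors are analytic for $\Lambda_n$, so it is essentially skew-adjoint. The choice of $q_\alpha$ gives
\begin{equation}\label{eq.balance}
[\Lambda,\rho^{1/2}\otimes\Phi_0^{1/2}]=0 .
\end{equation}

\begin{lemma}\label{lem.swap}
$\|U_{\pi/2}(\tilde\rho^{\otimes n}\otimes\Phi_0)U_{\pi/2}^*-\tau_{\ep l}^{\otimes n}\otimes\Phi_z\|_1\le C\kappa$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_{\ep l}$ and $X=(\tau^{1/2})^{\otimes n}\otimes\Phi_0^{1/2}$. Put
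$$
v_t=e^{\ep\cos t\,G(z)},\qquad D_t=v_t^{\otimes n}\otimes D(z\sin t),\qquad Y_t=U_t^*D_tXD_t^*U_t .
$$
The norm to be estimated is $\|Y_0^2-Y_{\pi/2}^2\|_1\le2\|Y_0-Y_{\pi/2}\|_2$. The operator $D_tXD_t^*$ remains Hilbert--Schmidt after multiplication on either side by polynomials in $\ba_\alpha,\ba_\alpha^*$, so we may differentiate $Y_t$. We have
$$
D_t^*\dot D_t=-\ep\sin t\sum_kG(z)^{(k)}+\cos t\sum_\alpha(z_\alpha\ba_\alpha^*-\bar z_\alpha\ba_\alpha).
$$
In $D_t^*\Lambda_nD_t$, the shift $\ba_\alpha\mapsto\ba_\alpha+z_\alpha\sin t$ produces exactly the first of these terms, since $v_t$ commutes with $G(z)$. Therefore
$$
D_t^*\Lambda_nD_t-D_t^*\dot D_t=\ep\sum_k\tilde\Lambda^{(k)},\qquad
\|\dot Y_t\|_2=\ep\Big\|\sum_k[\tilde\Lambda^{(k)},X]\Big\|_2,
$$
where $\tilde\Lambda$ is $\Lambda$ with $b_\alpha$ replaced by $\tilde b_\alpha=v_t^*b_\alpha v_t-\ep z_\alpha\cos t$.

Both $\tilde b_\alpha-b_\alpha$ and $\tau^{1/2}-\rho^{1/2}$ are $O(\ep r)$. By \eqref{eq.balance}, the commutator $Z=[\tilde\Lambda,\tau^{1/2}\otimes\Phi_0^{1/2}]$ satisfies $\|Z\|_2\le C\ep r$. Moreover $\Tr(\tau b_\alpha)=0$, so
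$$
\Tr(\tau\tilde b_\alpha)=\ep\cos t\,\big(\Tr(\tau[b_\alpha,G(z)])-z_\alpha\big)+O(\ep^2r^2)=O(\ep^2r^2).
$$
Decompose $Z=\tau^{1/2}\otimes Z_0+Z_\perp$, with $Z_\perp$ orthogonal to $\tau^{1/2}$ in the first factor. Then
$$
Z_0=\sum_\alpha\big[\Tr(\tau\tilde b_\alpha)\ba_\alpha^*-\Tr(\tau\tilde b_\alpha^*)\ba_\alpha,\ \Phi_0^{1/2}\big],\qquad\|Z_0\|_2\le C\ep^2r^2 .
$$
The contributions of $Z_\perp$ from different sites are orthogonal to each other and to those of $Z_0$. Hence
$$
\|\dot Y_t\|_2^2=\ep^2\big(n^2\|Z_0\|_2^2+n\|Z_\perp\|_2^2\big)\le C\ep^2r^4 ,
$$
and we integrate over $[0,\pi/2]$.
\end{proof}

\subsection{Changes inside the eigenspaces}

It remains to compare $\tau_{\ep l}^{\otimes n}$ with $\gamma_l$. These density matrices lie in $\cN^{\otimes n}$, so we work in that algebra. We use an approximate joint measurement of the fluctuation observables with Gaussian pointers, in the manner of Arthurs and Kelly \cite{AK}. Let $\nu$ be the centred normal law on $\cX$ with covariance $\ep^{-1}$ times the identity, and let $g$ be the square root of its density. Define
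$$
Q(x)=(2\pi)^{-\dim\cX/2}\int g(p)e^{-i(p,x)}(e^{i\ep p})^{\otimes n}\,dp,\qquad M(x)=Q(x)^*Q(x).
$$
Extend $(\cdot,\cdot)$ bilinearly to the complexification of $\cX$ and write $t^2=(t,t)$. Plancherel's formula gives
\begin{equation}\label{eq.ft}
\begin{split}
\hat M(t):=\int e^{i(t,x)}M(x)\,dx&=e^{-\ep t^2/8}\int A(\ep p,\ep t)^{\otimes n}\,\nu(dp),\\
A(p,t)&:=e^{-i(p-t/2)}e^{i(p+t/2)} .
\end{split}
\end{equation}
Shifting the contour shows that $Q$ decays faster than every exponential, so \eqref{eq.ft} holds for complex $t$ as well. At $t=0$ it shows that $M(x)dx$ is a measurement. Its outcome density is $f_l(x)=\Tr(\tau_{\ep l}^{\otimes n}M(x))$. We also need the tilted density
$$
\tilde f_l(x)=e^{(l,x)}f_0(x)/\hat f_0(-il).
$$

We begin with three observations. First, let $\|x\|_{q,\varphi}=\varphi(|x|^q)^{1/q}$ on $\cN$. The Lie product formula and H\"older's inequality give $\|e^{a+ia'}\|_{q,\varphi}\le\|e^a\|_{q,\varphi}$ for $a,a'\in\cX$. Also $1\le\varphi(e^a)\le e^{C|a|^2}$, by the inequalities of Jensen and Hoeffding. H\"older's inequality with three equal exponents now yields
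\begin{equation}\label{eq.global}
|\Tr(\tau_aA(p,t))|\le\exp\big(C|a|^2+C|\Im t|^2\big)
\end{equation}
for all $a,p\in\cX$ and all complex $t$.

Secondly, near the origin define the analytic functions
$$
\psi(a,p,t)=\log\Tr(\tau_aA(p,t)),\qquad\tilde\psi(a,p,t)=\psi(0,p,t-ia)-\psi(0,p,-ia).
$$
Each of them, denoted by $\Psi$, satisfies
\begin{equation}\label{eq.jets}
\begin{gathered}
\Psi(a,p,0)=0,\qquad\partial_t\Psi(0,p,0)=0,\\
\Psi(a,0,t)=i(a,t)-\tfrac12t^2+O\big((|a|+|t|)^3\big).
\end{gathered}
\end{equation}
For the second identity, note that the derivative of $A(p,\cdot)$ at $0$ in the direction $t$ is an average of conjugates of $it$ by unitaries of $\cN$, and that $\varphi$ is a trace on $\cN$.

Thirdly, consider the weight
$$
w(p)=\varphi(A(\ep p,-i\ep l))^n=\|e^{i\ep p+\ep l/2}\|_{2,\varphi}^{2n}.
$$
It is even in $p$ by the trace property, and $w(p)\le w(0)$ with $w(0)\ge1$. Evenness and \eqref{eq.jets} give $\psi(0,p,-ia)-\psi(0,0,-ia)=O(|p|^2|a|^2)$. Hence $w(p)\ge e^{-C\kappa}w(0)$ for $\ep|p|^2\le1$, and $\int w\,d\nu\ge cw(0)$. The probability measure $\nu_l=w\nu/\int w\,d\nu$ is therefore symmetric and satisfies $\nu_l\le C\nu$.

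\begin{lemma}\label{lem.meas}
$\|f_l-\gamma_l\|_1+\|\tilde f_l-\gamma_l\|_1\le C\kappa$.
\end{lemma}

\begin{proof}
Let $f$ be either density and put $\chi(t)=e^{-i(l,t)}\hat f(t)-e^{-t^2/2}$. Let $y$ run over an orthonormal basis of $\cX$ and its negatives. By Cauchy--Schwarz,
$$
\|f-\gamma_l\|_1\le C\sum_y\|e^{(y,\,\cdot\,-l)}(f-\gamma_l)\|_{L^2}.
$$
By Plancherel's formula it suffices to bound the $L^2$ norm of $\chi$ on each plane $\Im t=y$ by $C\kappa$.

By \eqref{eq.ft}, $\hat f(t)$ is a prefactor $\pi(t)$ times an integral over $p$. The prefactor is $e^{-\ep t^2/8}$ for $f_l$ and $e^{-\ep(t^2-2i(l,t))/8}$ for $\tilde f_l$. On these planes,
$$
|\pi(t)|\le Ce^{-\ep|t|^2/8},\qquad|\pi(t)-1|\le C\kappa(1+|t|)^2 .
$$
Fix a small $\delta_0>0$. By \eqref{eq.global} and $\int w\,d\nu\ge c$, the integrand with respect to $\nu$, multiplied by $e^{-i(l,t)}$, has modulus at most $Ce^{Cr^2}=Ce^{C\kappa/\ep}$. The Gaussian tails of $\nu$ and $\pi$ then show that the region where $\ep|p|>\delta_0$ or $\ep|t|>\delta_0$ contributes $O(e^{-c/\ep})$ to the $L^2$ norm, once $\kappa$ is small in terms of $\delta_0$.

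On the remaining region we integrate $\exp(n\Psi(\ep l,\ep p,\ep t))$ against $\mu(dp)$, where $(\Psi,\mu)$ is $(\psi,\nu)$ or $(\tilde\psi,\nu_l)$. Taylor's formula and \eqref{eq.jets} give
$$
n\Psi(\ep l,\ep p,\ep t)=i(l,t)-\tfrac12t^2+E_1+E_2,
$$
where $E_1$ is linear in $p$ and
$$
|E_1|\le C\ep|p||t|(r+|t|),\qquad|E_2|\le C\ep^2|p|^2|t|(r+|t|)+C\ep|t|(r+|t|)^2 .
$$
Note that $\ep r|p||t|\le\sqrt\kappa(\ep|p|^2+|t|^2)$. Taking $\delta_0$ and then $\kappa$ small, we obtain
$$
|E_1|+|E_2|\le1+\tfrac14|t|^2+\tfrac14\ep|p|^2,\qquad
|E_1|^2+|E_2|\le C\kappa(1+\ep|p|^2)(1+|t|)^4 .
$$
We now use
$$
|e^{E_1+E_2}-1-E_1|\le(|E_1|^2+|E_2|)e^{|E_1|+|E_2|}.
$$
The term $E_1$ integrates to zero because $\mu$ is symmetric. Since $\mu\le C\nu$ and $|e^{-t^2/2}|\le Ce^{-|t|^2/2}$, the part of $\chi(t)$ not covered by the tail estimate is bounded by $C\kappa(1+|t|)^4e^{-|t|^2/4}$. Its $L^2$ norm is $O(\kappa)$.
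\end{proof}

For the reverse direction, let $\mathcal P$ be the channel, acting on densities, which prepares $\rho^{\otimes n}M(x)/f_0(x)$ on input $x$. This is a density matrix because $\rho$ is central in $\cN$. Where $f_0(x)=0$ any fixed state may be used.

\begin{lemma}\label{lem.prep}
$\|\mathcal P(\gamma_l)-\tau_{\ep l}^{\otimes n}\|_1\le C\kappa$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.meas} we may replace $\gamma_l$ by $\tilde f_l$. Formula \eqref{eq.ft} at $t=-il$ gives
$$
\mathcal P(\tilde f_l)=\int\sigma(\ep l,\ep p)^{\otimes n}\,\nu_l(dp),\qquad
\sigma(a,p)=\frac{\rho A(p,-ia)}{\varphi(A(p,-ia))}.
$$
The states $\sigma(a,p)$ satisfy $\sigma(a,0)=\tau_a$ and $\sigma(0,p)=\rho$. Near the origin they are uniformly invertible in $\cN$, and their first two derivatives in $p$ are $O(|a|)$. For $\ep|p|\le\delta_0$, the curve $\sigma_y=\sigma(\ep l,y\ep p)$, $-1\le y\le1$, therefore has traceless derivatives
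$$
\sigma_y'=O(\ep^2r|p|),\qquad\sigma_y''=O(\ep^3r|p|^2).
$$
Expand $(\sigma_y^{\otimes n})''$ by the Leibniz rule and use $\|Y\|_1\le\|Y(\sigma_y^{-1/2})^{\otimes n}\|_2$. In the latter norm, terms with different sets of differentiated sites are orthogonal, because the derivatives are traceless. Hence
$$
\|(\sigma_y^{\otimes n})''\|_1\le C\big(\sqrt n\,\|\sigma_y''\|+n\|\sigma_y'\|^2\big)\le C\kappa\ep|p|^2 .
$$
The same bound holds for $\|\frac12(\sigma_1^{\otimes n}+\sigma_{-1}^{\otimes n})-\tau_{\ep l}^{\otimes n}\|_1$. Integrate it against the symmetric measure $\nu_l\le C\nu$. The region $\ep|p|>\delta_0$ contributes $O(e^{-c/\ep})$.
\end{proof}

\subsection{The general case and optimality}

\begin{theorem}\label{th.rate}
Let $\rho_\theta$ have constant rank near $\theta_0$ and satisfy \eqref{eq.smooth}. There are $c,C>0$ such that
$$
\Delta(\cE_n^r,\cG^r)\le\frac{Cr^2}{\sqrt n}\qquad\text{whenever }1\le r\le cn^{1/4}.
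$$
The channels achieving this bound depend only on $\rho$ and $n$.
\end{theorem}

\begin{proof}
In one direction, attach oscillators in the state $\Phi_0$, apply $U_{\pi/2}$, and measure $M$ on the $n$ systems, completing the measurement arbitrarily on $1-s^{\otimes n}$. In the other, apply $\mathcal P$ to the classical variable, apply $U_{\pi/2}^*$, and discard the oscillators. Channels contract the trace norm, so Lemmas \ref{lem.simple}--\ref{lem.prep} bound both errors by $C\kappa$.
\end{proof}

No choice of channels gives a better power of $n$ in general.

\begin{proposition}\label{prop.lower}
Fix $r$. Suppose that for some $|u|\le r$ we have $\rho_{\theta_0+yu}=\rho(1+yl)$ for small real $y$, where $l\in\cX$ and $\varphi(l^3)\ne0$. Then $\liminf_n\sqrt n\,\Delta(\cE_n^r,\cG^r)>0$.
\end{proposition}

\begin{proof}
Restrict both experiments to $\{0,u\}$. They are then equivalent to classical experiments, since the two states commute and $z(u)=0$. For a classical pair with densities $p_0,p_1$ put
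$$
B=\min_{0\le x\le1}\int\big(x^2p_0+(1-x)^2p_1\big)=\int\frac{p_0p_1}{p_0+p_1}
=\int_{\mathbb R}\Big(\int p_0^{1/2-it}p_1^{1/2+it}\Big)\frac{dt}{2\cosh\pi t},
$$
where the minimum is over functions $x$. The first expression and Jensen's inequality show that the values $B_n$ and $B_\infty$ for our two experiments satisfy $|B_n-B_\infty|\le2\Delta(\cE_n^r,\cG^r)$.

Let $\beta=t^2+1/4$. The inner integrals are $\varphi((1+\ep l)^{1/2+it})^n$ and $e^{-\beta|l|^2/2}$, and
$$
\varphi\big((1+\ep l)^{1/2+it}\big)=1-\tfrac12\beta\ep^2|l|^2+\tfrac16\beta(\tfrac32-it)\ep^3\varphi(l^3)+O\big(\ep^4(1+|t|)^4\big).
$$
Since $|x^n-y^n|\le n|x-y|$ in the unit disc, the inner integrals differ by at most $C\ep(1+|t|)^4$. Taking real parts and using dominated convergence,
$$
\sqrt n(B_n-B_\infty)\to\varphi(l^3)\int_{\mathbb R}\frac{\beta e^{-\beta|l|^2/2}}{8\cosh\pi t}\,dt ,
$$
which is nonzero.
\end{proof}

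Consider the model of all states on $\mathbb C^d$, $d\ge2$, in affine coordinates at a faithful $\rho$. The matrix $|e_i\>\<e_i|-\lambda_i$ belongs to $\cX$ and has third moment $\lambda_i(1-\lambda_i)(1-2\lambda_i)$. For fixed $r\ge1$, the distance is therefore exactly of order $n^{-1/2}$ at every faithful state, with the possible exception of the maximally mixed qubit.

\section{Application to qubit states}\label{sec.qubit}

Take $\rho=(1+\mu\sigma_z)/2$ and the local states $\rho+(\vec u\cdot\vec\sigma)/(2\sqrt n)$, where $\vec\sigma$ denotes the Pauli matrices. For $0<\mu<1$ there is one oscillator and $\cX$ is one dimensional, with
$$
q=\frac{1-\mu}{1+\mu},\qquad z=\frac{u_x+iu_y}{2\sqrt\mu},\qquad
|l|^2=\frac{u_z^2}{1-\mu^2},\qquad\varphi(l^3)=-\frac{2\mu u_z^3}{(1-\mu^2)^2}.
$$
After rescaling the classical variable, the limit is $N(u_z,1-\mu^2)\otimes\Phi_z$, as in \cite{GJK,KG}. The unitary $U_{\pi/2}$ is a collective spin-oscillator coupling, and $M$ measures the total spin along $z$ with added Gaussian noise. On fixed balls these operations attain the optimal order $n^{-1/2}$.

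At $\mu=0$ there is no oscillator, $\cN=M_2$ and $l=\vec u\cdot\vec\sigma$. The limit is the classical experiment $N(\vec u,1_3)$. Although the states do not commute, the $n$ qubits can be measured and then prepared again from the outcome, with error $O(r^2/\sqrt n)$ in their joint state.

\section{Concluding remarks}

Strong local asymptotic normality for independent quantum systems holds under the same smoothness assumption as Le Cam's classical theorem, and its rate for smooth finite dimensional models of constant rank is $n^{-1/2}$. The following questions are not settled here.

\medskip\noindent
1. Theorem \ref{th.main} gives no rate and needs a relatively compact set of tangent vectors. For pure states, noncompact and growing neighbourhoods are allowed in \cite{BGN}. An extension to mixed states would be useful in nonparametric estimation.

\medskip\noindent
2. The constant in Theorem \ref{th.rate} depends on the dimension and on the gaps between distinct eigenvalues. We do not know the best dependence on these quantities or on $r$.

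\medskip\noindent
3. Corollary \ref{cor.ws} and the free group example raise the question whether injective algebras are the only limit algebras for which weak convergence always implies strong convergence.

\medskip\noindent
4. Theorem \ref{th.crit} does not use independence. It may apply to correlated states whenever a central limit theorem is available for both the observables and their commutant.

\end{document}
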